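# Infinitely many elastic collisions of convex rigid bodies in free space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Sinai's question on the finiteness of the number of collisions for convex rigid bodies that translate and spin in free space. For three or more analytic convex bodies, in any dimension, we show that every motion has finitely many collisions if and only if each body is a ball centred at its centre of mass. Two bodies can already collide infinitely often. In the plane this is governed by an angle between contact normals: it happens for identical homogeneous ellipses with axis ratio above $1+\sqrt2$, and not for ratios up to $1.7$. In space it happens for every homogeneous triaxial ellipsoid, whatever its partner. The collisions are binary and transversal, and the motions converge to a grazing periodic orbit. For positively curved bodies, such motions have measure zero.

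## 1. Introduction

The subject of this article is the number of collisions in a finite system of rigid bodies in free space. The bodies are convex, no external force acts on them, and their collisions are elastic and frictionless. For balls this is the hard-sphere gas. For other shapes it is the basic model of a gas of rotating molecules, and a billiard in the space of positions and orientations [9].

For balls the theory is well developed. Sinai asked whether they can collide infinitely often, and Vaserstein [20] and Galperin [11] proved that they cannot (see also [6, 14]). Burago, Ferleger and Kononenko [4] bounded the number of collisions in terms of the number, masses and radii of the balls. A bound of this kind enters the long-time derivation of the Boltzmann equation [10]. Exponential lower bounds are known [5, 18], and local finiteness has been extended to semi-dispersing billiards in normed spaces [2].

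Much less is known for other shapes, because the obstacles in configuration space are no longer convex. The available results concern well-posedness for analytic data [1, 19], the behaviour at a single tangential contact [17, 21], and particular systems such as a dumbbell hitting a floor [3]. Infinitely many reflections occur in billiard tables of low regularity [13] and in inelastic collapse [7], but neither mechanism concerns elastic analytic bodies. To our knowledge, Sinai's question has not been decided for such bodies, even for two ellipses.

Here we show that the finiteness theorem characterises balls. Among three or more bodies, a single one that is not a centred ball suffices to produce a motion with infinitely many collisions, for any masses and in any dimension (Theorem 1). For two bodies in the plane we give a necessary condition and a sufficient one, which differ only in borderline cases (Theorem 2). Nearly circular pairs always stop colliding, while elongated ellipses need not. In space, a triaxial ellipsoid can collide forever with any other body, however close it is to a sphere (Theorem 3). Finally, for positively curved bodies, finiteness survives for almost every initial state (Theorem 4).

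The mechanism is simple. Let a body spin between two others at rest, so that its tip just brushes each of them in turn. If a slowly approaching neighbour is hit just after the tip has passed, it meets a receding surface and gives part of its energy to the spin. Seen from the centres of mass, the collision is inelastic, with a restitution coefficient set by the timing. Suitable timings produce a zigzag like that of three inelastic particles on a line [7], but lasting for infinite time.

The difficulty is that the dynamics is singular at a grazing orbit. We avoid the singularity by treating impact data as independent unknowns, an idea used for periodic orbits of impact oscillators by Nordmark [16] and by Ghosh and Simpson [12]. Our finiteness results start from the convexity of the moment of inertia, which is classical for balls [6, 14, 20].

We first fix the notation and state a general criterion (Sect. 2). We then apply it to three or more bodies, to planar pairs and to spatial pairs (Sects. 3–5). Typical motions are discussed in Sect. 6 and specific shapes in Sect. 7. The longer proofs are in the Appendices.

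## 2. The framework of the construction

We consider $N$ bodies $K_1,\dots,K_N\subset\mathbb R^d$, $d\ge2$. Each is compact and convex, with nonempty interior and real-analytic boundary. It carries a mass distribution with total mass $m_i$, centre of mass at the origin, and positive definite matrix of second moments $S_i=\int\xi\xi^{\top}dm$. The origin is then interior to $K_i$.

Let $a_i=\max_{K_i}|\xi|$. The points of $K_i$ with $|\xi|=a_i$ are its *tips*. The boundary is positively curved at a tip, since the body lies in the ball of radius $a_i$. We call $K_i$ *round* if it equals this ball. In particular, a ball with an off-centre mass is not round.

Body $i$ occupies $x_i+R_iK_i$. The configuration space $Q=(\mathbb R^d\times SO(d))^N$ carries the kinetic energy metric
$$
\langle\dot q,\dot q\rangle=\sum_i m_i|\dot x_i|^2+\operatorname{tr}(\dot R_iS_i\dot R_i^{\top}).
$$
Free motions are its geodesics: $\ddot x_i=0$, and $R_i^{\top}\ddot R_iS_i$ is symmetric.

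If $H_i$ is the support function of $K_i$, the *gap* between two bodies is
$$
g_{ij}(q)=\max_{|u|=1}\big[u\cdot(x_j-x_i)-H_i(R_i^{\top}u)-H_j(-R_j^{\top}u)\big].\tag{2.1}
$$
It is positive when they are disjoint and zero when they touch. In the latter case the maximiser $u$ is the common normal. If $r_i,r_j$ join the centres of mass to the contact point, then
$$
dg_{ij}=u\cdot\big(\delta x_j+\delta R_jR_j^{\top}r_j-\delta x_i-\delta R_iR_i^{\top}r_i\big).\tag{2.2}
$$
When both surfaces are positively curved at the contact point, the maximum is nondegenerate, so $g_{ij}$ is analytic near $q$.

A *collision* on the wall $g=0$ is the usual frictionless elastic one,
$$
\dot q^+=\dot q^-+\lambda\nabla g,\qquad dg(\dot q^-)+\tfrac12\lambda|\nabla g|^2=0,\qquad\lambda>0.\tag{2.3}
$$
A *regular motion* is a continuous path defined for all times from some instant on. It is free, with all gaps positive, except at a set of times with no finite accumulation point. At each of these times exactly one gap vanishes and (2.3) holds. Thus grazing, sliding and simultaneous collisions are all excluded.

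Our motions converge to a free motion $q^\circ$ of period $T$ along which all gaps are nonnegative. A *contact* of $q^\circ$ is a pair $(g,t)$, with $g$ one of the gaps and $g(q^\circ(t))=0$. We select *active* contacts $(g_k,t_k)$, $k\in\mathbb Z$, with
$$
t_k<t_{k+1},\qquad t_{k+\ell}=t_k+T,\qquad g_{k+\ell}=g_k
$$
for some integer $\ell\geq1$. The other contacts are *passive*.

Let $G_k$ be a positive multiple of $g_k$, with $G_{k+\ell}=G_k$, and put $n_k=\nabla G_k(q^\circ(t_k))$. Let $J_k$ be the Jacobi field along $q^\circ$ with $J_k(t_k)=0$ and $J_k'(t_k)=n_k$. It is the linear response to an impulse at time $t_k$. We require three conditions.

- **(i)** Both surfaces are positively curved at every contact, and $t_k$ is an isolated zero of $g_k(q^\circ(t))$.
- **(ii)** $\langle n_{k+1},J_k(t_{k+1})\rangle\ne0$ for all $k$. Thus each impulse can be used to aim at the next active contact.
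- **(iii)** For some $\rho\in(0,1)$ the series
$$
Y(t)=-\sum_{j:\,t_j>t}\rho^jJ_j(t)\tag{2.4}
$$
and its termwise derivative converge absolutely. Moreover, $dg(Y(t))=0$ at every active contact and $dg(Y(t))>0$ at every passive one.

The field $Y$ is continuous, is a Jacobi field between the times $t_k$, and satisfies
$$
Y'(t_k^+)-Y'(t_k^-)=\rho^kn_k,\qquad Y(t+T)=\rho^{\ell}Y(t).
$$
It describes the desired motion to first order, and the following criterion turns it into a true one.

**Proposition 1.** *Under (i)–(iii) there is a regular motion that converges exponentially to $q^\circ$ and has one collision for each sufficiently large $k$. This collision occurs on $g_k=0$ at time $t_k+o(1)$, and changes the velocity by $\rho^k(n_k+o(1))$.*

The proof has three steps (Appendices A.1–A.3). First, we prescribe the collision times and choose each impulse so that the next collision occurs on schedule. This gives a smooth map. Second, we solve for the states and times that make all collisions elastic. Third, we check that no other contact occurs.

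The next lemma verifies (ii) and most of (iii) in both of the first two cases.

**Lemma 2.** *Let $\ell=2$. Suppose that the gradients at the active contacts $t_0,t_1$ are positive multiples of constant unit vectors $\nu_0,\nu_1$ in a flat Riemannian factor of $Q$, with $\langle\nu_0,\nu_1\rangle=-c$ and $0<c<1$. Then $G_0,G_1,\rho$ can be chosen so that (ii) holds, (2.4) and its derivative converge absolutely, and $\langle\nu_i,Y(t)\rangle$ is zero on $t_i+T\mathbb Z$ and positive elsewhere.*

*Proof.* Write $n_i=\kappa_i\nu_i$ with $\kappa_i>0$. By flatness $J_k(t)=(t-t_k)n_k$, which gives (ii) and convergence. With $\alpha=t_1-t_0$ and $\beta=T-\alpha$, summation gives
$$
\langle\nu_0,Y(t_0)\rangle=\frac{\kappa_0T\rho^2-c\kappa_1\rho(\alpha+\beta\rho^2)}{(1-\rho^2)^2},\qquad
\langle\nu_1,Y(t_1)\rangle=\rho\,\frac{\kappa_1T\rho^2-c\kappa_0\rho(\beta+\alpha\rho^2)}{(1-\rho^2)^2}.
$$
Both vanish for a suitable positive ratio $\kappa_1/\kappa_0$ if
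$$
T^2\rho^2=c^2(\alpha+\beta\rho^2)(\beta+\alpha\rho^2).\tag{2.5}
$$
The left side is the smaller at $\rho=0$ and the larger at $\rho=1$, so there is a root in $(0,1)$.

Now $\langle\nu_0,Y\rangle$ vanishes at $t_0$ and $t_2$. Between them it is affine, except that its slope drops by $c\kappa_1\rho$ at $t_1$. It is therefore positive on $(t_0,t_2)$. The same argument applies to $\nu_1$, and the scaling of $Y$ gives the claim for all $t$. ∎

## 3. Case I: Three or more bodies

**Theorem 1.** *Let $N\ge3$ and $d\ge2$. A regular motion with infinitely many collisions exists if and only if at least one body is not round.*

If all bodies are round, the rotations decouple and the centres move as hard balls. The number of collisions is then finite, for arbitrary masses and radii [4, 14].

Suppose now that $K_2$ is not round. The set of its tip directions,
$$
\Theta=\{v:\ |v|=1,\ a_2v\in K_2\},
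$$
is a nonempty proper subset of the sphere. We need a rotation that brings a tip alternately to two opposite directions. Appendix B provides a free rotation $R(t)$ of $K_2$, a matrix $W\in SO(d)$ and a unit vector $u$ such that
$$
R(t+1)=WR(t),\qquad W^2=I,\qquad Wu=-u,\tag{3.1}
$$
and such that the curve $R(t)^{\top}u$ meets both $\Theta$ and its complement. We shift time so that $R(0)^{\top}u\in\Theta$.

Define $q^\circ$, of period $2$, as follows. Body 2 performs this rotation with $x_2=0$. Bodies 1 and 3 are at rest, with
$$
x_1=-(a_1+a_2)u,\qquad x_3=(a_2+a_3)u,
$$
each with a tip pointing at the origin. Any other bodies are at rest far away from these and from one another.

The circumscribed balls of the first three bodies meet only at $\pm a_2u$. Hence no overlap occurs, and the only contacts are
$$
g_{23}=0\iff R(t)^{\top}u\in\Theta,\qquad g_{12}=0\iff R(t+1)^{\top}u\in\Theta.
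$$
All of them are tip to tip. They are isolated, because the radial function of $K_2$ along $R(t)^{\top}u$ is analytic and is not identically $a_2$. We take as active contacts $(g_{23},k)$ for even $k$ and $(g_{12},k)$ for odd $k$, so (i) holds.

At every contact the vectors $r_i,r_j$ in (2.2) are parallel to $u$. Since $\delta R\,R^{\top}$ is skew, the rotational terms vanish:
$$
dg_{23}=u\cdot(\delta x_3-\delta x_2),\qquad dg_{12}=u\cdot(\delta x_2-\delta x_1).
$$
The unit gradients are therefore two constant vectors $\nu_0,\nu_1$ in the translational factor of $Q$. Their scalar product is $-c$, with
$$
c=\sqrt{\frac{m_1m_3}{(m_1+m_2)(m_2+m_3)}}\in(0,1).\tag{3.2}
$$
A passive contact of $g_{23}$ has unit gradient $\nu_0$ and occurs at a time that is not an even integer. Likewise, a passive contact of $g_{12}$ has unit gradient $\nu_1$ and occurs at a time that is not an odd integer. Lemma 2 thus gives (ii) and (iii), and Proposition 1 completes the proof. ∎

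## 4. Case II: Two bodies in the plane

Let $N=d=2$, and let both boundaries be positively curved. Write $\theta_i$ for the orientation angles, $I_i$ for the moments of inertia, and $x=x_2-x_1$. The space $Q$ is flat.

We regard $H_i$ as a function of the angle. At a contact with normal $u=(\cos\varphi,\sin\varphi)$, put
$$
\tau_1=H_1'(\varphi-\theta_1),\qquad\tau_2=H_2'(\varphi+\pi-\theta_2).
$$
With $u^\perp=(-\sin\varphi,\cos\varphi)$, formula (2.1) gives
$$
dg=u\cdot\delta x+\tau_1\delta\theta_1+\tau_2\delta\theta_2,\qquad x\cdot u=H_1+H_2>0,\qquad x\cdot u^\perp=\tau_1+\tau_2.\tag{4.1}
$$
The gradients $n,\tilde n$ at two contacts have scalar product
$$
\langle n,\tilde n\rangle=\Big(\frac1{m_1}+\frac1{m_2}\Big)u\cdot\tilde u+\frac{\tau_1\tilde\tau_1}{I_1}+\frac{\tau_2\tilde\tau_2}{I_2}.\tag{4.2}
$$
We call a *meshing* a nonconstant periodic free motion without overlap. The centres are then at rest, and the bodies turn like gears.

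**Theorem 2.**

*(a) If some meshing has isolated contacts, two of which satisfy $\langle n,\tilde n\rangle<0$, then there is a regular motion with infinitely many collisions.*

*(b) If there is a regular motion with infinitely many collisions, then some meshing has two contacts with $\langle n,\tilde n\rangle\le0$.*

To prove (a), let $(\omega_1,\omega_2)\ne0$ be the angular velocities of the meshing. At a contact the gap has a minimum in time, so $\omega_1\tau_1+\omega_2\tau_2=0$. This relation and the last one in (4.1) are two independent linear conditions on $(u,\tau_1,\tau_2)$. All contact gradients therefore lie in one plane, and $x\cdot u>0$ confines them to an open half-plane.

There are finitely many contacts per period. Their gradients are thus nonnegative combinations of two extreme unit gradients $\nu_0,\nu_1$, and by hypothesis $-1<\langle\nu_0,\nu_1\rangle<0$. In each period we make active one contact with unit gradient $\nu_0$ and one with unit gradient $\nu_1$.

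As there is only one gap, passive contacts occur at times different from the active ones. At such times both $\langle\nu_0,Y\rangle$ and $\langle\nu_1,Y\rangle$ are positive, by Lemma 2. Conditions (i)–(iii) follow, and Proposition 1 proves (a). Part (b) is proved in Appendix C. ∎

By (4.1) and (4.2), part (b) rules out infinitely many collisions when the masses and moments are given and $H_1',H_2'$ are small enough. It also rules them out when one body is round. Indeed, in a meshing the other body either stays at rest or touches only with its tips, and in both cases all contact gradients coincide.

## 5. Case III: Two bodies in space

The last two statements have no analogue in three dimensions, where a free rotation can be unstable.

**Theorem 3.** *Let $N=2$ and $d=3$. If $K_1$ is a homogeneous ellipsoid with three different semi-axes, then for every $K_2$ there is a regular motion with infinitely many collisions.*

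Let the semi-axes be $b_1>b_2>b_3$, along $e_1,e_2,e_3$. The principal moments of inertia then satisfy $I_1<I_2<I_3$. Let $R^\circ(t)$ be the rotation about $e_2$ by the angle $2\pi t$. With its centre at the origin, the ellipsoid sweeps out the spheroid
$$
\frac{\xi_1^2+\xi_3^2}{b_1^2}+\frac{\xi_2^2}{b_2^2}\le1.
$$
Take the point $P=(b_1\cos\chi,b_2\sin\chi,0)$ of its surface, with $0<\chi<\pi/2$, and let $u$ be the outer unit normal there. Place body 2 at rest, with $x_2=P+a_2u$ and a tip at $P$. Its circumscribed ball meets the spheroid only at $P$.

Since $b_3<b_1$, we have $P\in R^\circ(t)K_1$ exactly when $t\in\frac12\mathbb Z$. These are the contact times. We make the integers active, so that $T=\ell=1$ and (i) holds, and we take $G_k=g_{12}$.

Write the perturbed orientation of body 1 as $R^\circ$ followed by a small rotation with vector $\delta\phi$. At every contact, (2.2) becomes
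$$
dg=u\cdot(\delta x_2-\delta x_1)+\tau\,\delta\phi_3,\qquad u\times P=\tau e_3.
$$
Here $\tau\ne0$, because $b_1\ne b_2$, and $\tau\to0$ as $\chi\to0$.

We now compute $J_0$. The impulse gives the centres a relative velocity $\gamma u$, where $\gamma=1/m_1+1/m_2$. It exerts no torque on body 2, and it changes the angular momentum $M=2\pi I_2e_2$ of body 1 by $\tau e_3$.

Let $L=R^{\top}M$ be the angular momentum in the body frame and $\mathcal I=\operatorname{diag}(I_1,I_2,I_3)$. Euler's equation $\dot L=L\times\mathcal I^{-1}L$ linearises to
$$
\delta\dot L_1=-2\pi\beta_3\,\delta L_3,\qquad\delta\dot L_2=0,\qquad\delta\dot L_3=-2\pi\beta_1\,\delta L_1,
$$
with $\beta_1=I_2/I_1-1>0$ and $\beta_3=1-I_2/I_3>0$. Starting from $\delta L(0)=\tau e_3$, we obtain
$$
\delta L_1=-\frac{2\pi\beta_3\tau}{\mu}\sinh\mu t,\qquad\delta L_3=\tau\cosh\mu t,\qquad\mu=2\pi\sqrt{\beta_1\beta_3}.
$$
Since $\delta\dot\phi=R^\circ\mathcal I^{-1}\delta L$, both $J_0$ and $J_0'$ are $O(e^{\mu|t|})$. As $J_j(t)=J_0(t-j)$, the series (2.4) and its derivative converge absolutely for $\rho<e^{-\mu}$.

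Conservation of angular momentum reads $\delta\phi\times M+R^\circ\delta L=\tau e_3$. For $t\in\frac12\mathbb Z$, its first component is $2\pi I_2\,\delta\phi_3=\cos(2\pi t)\,\delta L_1$. At these times, therefore,
$$
D(t):=dg(J_0(t))=\gamma t-\kappa\cos(2\pi t)\sinh\mu t,\qquad\kappa=\frac{\tau^2\beta_3}{I_2\mu}>0.
$$
Choose $\chi$ so small that $D(1)>0$. This is condition (ii). Because $D$ is odd,
$$
dg(Y(0))=\sum_{j\ge1}\rho^j\big(\gamma j-\kappa\sinh\mu j\big),\qquad
dg(Y(\tfrac12))=\sum_{j\ge1}\rho^j\big(\gamma(j-\tfrac12)+\kappa\sinh\mu(j-\tfrac12)\big).
$$
The first sum is positive for small $\rho$ and tends to $-\infty$ as $\rho\uparrow e^{-\mu}$, so it vanishes at some $\rho\in(0,e^{-\mu})$. The second sum is positive. Hence (iii) holds, and Proposition 1 proves the theorem. ∎

## 6. Typical motions

The motions constructed above are exceptional, and they share one feature with all other counterexamples: some bodies stay together forever.

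**Theorem 4.** *Let $N\ge2$ and $d\ge2$, and let all boundaries be positively curved. In a regular motion with infinitely many collisions there is a set of at least two bodies that eventually collide only among themselves and whose mutual distances remain bounded. The initial states of all such motions have Liouville measure zero.*

The proof is in Appendix D.

## 7. Examples

We now evaluate the criteria for three families of shapes.

### Three bodies of equal mass

Take three bodies of equal mass, at least one of them not round, for instance two centred balls and a slightly loaded one. Then (3.2) gives $c=1/2$, and (2.5) with $\alpha=\beta=1$ gives $\rho=2-\sqrt3$, whatever the shapes.

At each collision the relative normal velocity of the two centres is reversed and, asymptotically, multiplied by $\rho^2=7-4\sqrt3$. This is the critical restitution coefficient for the collapse of three equal inelastic particles on a line [7].

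### Two identical ellipses

Take two homogeneous ellipses of unit mass with semi-axes $a>b$. Then
$$
I=\frac{a^2+b^2}{4},\qquad H(\varphi)^2=a^2\cos^2\varphi+b^2\sin^2\varphi.
$$
Consider the free motion
$$
x=(r,0),\qquad r=\sqrt{2(a^2+b^2)},\qquad\theta_1=t,\qquad\theta_2=t+\pi/2.
$$
Since $H(\theta_1)^2+H(\theta_2)^2=r^2/2$, the choice $u=(1,0)$ in (2.1) gives
$$
g\ge r-H(\theta_1)-H(\theta_2)\ge0.
$$
The last inequality is strict unless $t\in\frac\pi4+\frac\pi2\mathbb Z$. At those times $\tau_1=-\tau_2=\pm(a^2-b^2)/r$, with alternating sign. The two points extreme in the directions $\pm u$ then coincide, so the bodies touch.

This is a meshing with isolated contacts. For two consecutive ones, (4.2) gives
$$
\langle n,\tilde n\rangle=2-\frac{(a^2-b^2)^2}{I\,(a^2+b^2)},\tag{7.1}
$$
which is negative exactly when $a/b>1+\sqrt2$. By Theorem 2(a), *such ellipses can collide infinitely often.*

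In the other direction, put $w=2ab/(a^2+b^2)$. The identity $H'^2=a^2+b^2-H^2-a^2b^2/H^2$ yields
$$
|H'|\le a-b,\qquad |H'/H|\le\frac{a^2-b^2}{2ab}.
$$
By (4.1), the angle between $u$ and $x$ then has cosine at least $w$. Any two contacts with the same $x$ therefore satisfy
$$
\langle n,\tilde n\rangle\ge2(2w^2-1)-\frac{2(a-b)^2}{I}=2(2w^2+4w-5).
$$
For $a/b\le1.7$ we have $w>0.874$, and the right side is positive. By Theorem 2(b), *such ellipses collide finitely often in every regular motion.*

### Two identical spheroids

Spheroids are not covered by Theorem 3. However, two identical homogeneous spheroids, prolate or oblate, can move with their symmetry axes in a common plane. They then behave as ellipses with $I=(a^2+b^2)/5$. The quantity (7.1) is negative when $5(a^2-b^2)^2>2(a^2+b^2)^2$, so infinitely many collisions occur for $a/b\ge2.11$.

## 8. Concluding remarks

We have shown that, for three or more analytic convex bodies, the hard-ball finiteness theorem fails as soon as one body is not a centred ball. The failure involves no singular collision and no accumulation in finite time. It comes from a periodic grazing rotation that absorbs the energy of relative translation through a sequence of exponentially weaker impacts.

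For two bodies our classification is incomplete. Theorem 2 leaves out right angles and meshings in permanent contact, and we have not decided the case of ellipses with $1.7<a/b\le1+\sqrt2$. In space, Theorem 3 and the last example do not cover nearly spherical spheroids.

Proposition 1 uses analyticity only to ensure that the active contacts have finite order. Whether Theorem 1 extends to smooth bodies that have contact of infinite order with their circumscribed spheres remains open.

## Appendix A. Proof of Proposition 1

Constants denoted by $C$, or implied by $O(\cdot)$, are independent of $k$ and of the starting index $k_*$ introduced below.

### A.1. Step one

Put $h_k(s)=G_k(q^\circ(t_k+s))$. By (i), this function is analytic and nonnegative near $0$, with an isolated zero at $0$. The order of that zero is even; let $p\geq2$ be the largest order over $k$. On a small interval $|s|\le\delta_0$, the derivative $h_k'$ is strictly increasing, and
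$$
h_k''\ge0,\qquad0\le h_k(s)\le s\,h_k'(s),\qquad|s|^{p-1}\le C|h_k'(s)|.\tag{A.1}
$$

Let $\bar t_k=(t_{k-1}+t_k)/2$. Choose coordinates $z$ on $TQ$ centred at the state of $q^\circ$ at time $\bar t_k$, periodically in $k$. For small $(z,s,\lambda)$, let $P_k(t;z,s,\lambda)$ be the path that starts from $z$ at time $\bar t_k$, receives the velocity increment $\lambda\nabla G_k$ at time $t_k+s$, and is otherwise free. This path ignores the walls, so its state after the impulse is smooth in $(z,s,\lambda)$.

We require it to reach the next wall at time $t_{k+1}+s'$:
$$
G_{k+1}\big(P_k(t_{k+1}+s';z,s,\lambda)\big)=0.\tag{A.2}
$$
At the origin, the $\lambda$-derivative of the left side is $\langle n_{k+1},J_k(t_{k+1})\rangle$, which is nonzero by (ii). Hence (A.2) has a smooth local solution $\lambda=\Lambda_k(z,s,s')$. Let $F_k(z,s,s')$ be the state of the resulting path at time $\bar t_{k+1}$.

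For $z=0$ and $\lambda=0$ the path is $q^\circ$, whatever $s$ is, and the left side of (A.2) equals $h_{k+1}(s')$. Consequently $\Lambda_k(0,s,s')$ and $F_k(0,s,s')$ are $O(h_{k+1}(s'))$. Let $A_k=\partial_zF_k(0)$ and $B_k=\partial_z\Lambda_k(0)$. Taylor expansion in $z$ gives
$$
|F_k-A_kz|+|\Lambda_k-B_kz|\le C\big(|z|^2+(|s|+|s'|)|z|+h_{k+1}(s')\big).\tag{A.3}
$$

Let $y_k$ be the coordinate vector of $(Y,Y')(\bar t_k)$. The derivative of $P_k$ at the origin, in the direction $(z,s,\lambda)=(y_k,0,\rho^k)$, is $Y$ on $[\bar t_k,t_{k+1}]$. By (iii) it satisfies the linearisation of (A.2). Therefore
$$
B_ky_k=\rho^k,\qquad A_ky_k=y_{k+1},\qquad|y_k|\le C\rho^k.\tag{A.4}
$$

It remains to express elasticity. For $z=0$ and $\lambda=0$, the quantity $dG_k(\dot q^-)+\frac12\lambda|\nabla G_k|^2$ at time $t_k+s$ equals $h_k'(s)$. The equation in (2.3) thus reads
$$
h_k'(s)+w_k(z,s,\lambda)=0,\qquad|w_k|\le C(|z|+|\lambda|),\tag{A.5}
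$$
with $w_k$ smooth.

### A.2. Step two

Fix $C_0$ so that, for large $k$, we have $|w_k|\le C_0\rho^k$ whenever $|z-y_k|\le\rho^k$ and $|\lambda|\le2\rho^k$. Define the compact intervals
$$
U_k=\{s:\ |s|\le\delta_0,\ |h_k'(s)|\le C_0\rho^k\}.
$$
Put $\sigma=\rho^{p/(p-1)}$, so that $\rho^2\le\sigma<\rho$. By (A.1), for $s\in U_k$,
$$
|s|\le C\rho^{k/(p-1)},\qquad h_k(s)\le C\sigma^k.\tag{A.6}
$$
Choose $\vartheta\in(\sigma,\rho)$ such that $\vartheta^\ell$ is not the modulus of an eigenvalue of $\mathcal A=A_{\ell-1}\cdots A_0$.

For a large multiple $k_*$ of $\ell$, let $\mathcal B$ be the set of sequences $(\zeta_k,s_k)_{k\ge k_*}$ with $|\zeta_k|\le\vartheta^k$ and $s_k\in U_k$. It is convex, and compact in the product topology. For an element of $\mathcal B$, put
$$
z_k=y_k+\zeta_k,\qquad\lambda_k=\Lambda_k(z_k,s_k,s_{k+1}),\qquad e_k=F_k(z_k,s_k,s_{k+1})-A_kz_k.
$$
From (A.3), (A.4) and (A.6),
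$$
|e_k|\le C\sigma^k,\qquad|\lambda_k-\rho^k|\le C\vartheta^k.\tag{A.7}
$$
In particular, $\rho^k/2\le\lambda_k\le2\rho^k$ if $k_*$ is large.

We define a new sequence $(\tilde\zeta_k,\tilde s_k)$. The times are given by
$$
h_k'(\tilde s_k)=-w_k(z_k,s_k,\lambda_k).
$$
Since $h_k'$ is strictly increasing and vanishes at $0$, this determines $\tilde s_k\in U_k$ continuously when $k_*$ is large.

For the states we solve
$$
\tilde\zeta_{k+1}=A_k\tilde\zeta_k+e_k.\tag{A.8}
$$
Over one period, (A.8) becomes $\tilde\zeta_{k_*+(n+1)\ell}=\mathcal A\,\tilde\zeta_{k_*+n\ell}+f_n$. Here $f_n$ is a fixed linear combination of $\ell$ consecutive $e_k$, so
$$
|f_n|\le C(\sigma/\vartheta)^{k_*}\vartheta^{k_*+n\ell}.
$$
Let $\Pi_-$ and $\Pi_+$ be the spectral projections of $\mathcal A$ for the eigenvalues of modulus below and above $\vartheta^\ell$. The matrix $\mathcal A$ is invertible on the range of $\Pi_+$. Set
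$$
\tilde\zeta_{k_*+n\ell}=\sum_{0\le j<n}\mathcal A^{n-1-j}\Pi_-f_j-\sum_{j\ge n}\mathcal A^{n-1-j}\Pi_+f_j,
$$
and obtain the intermediate terms from (A.8). Both sums are dominated by geometric series, which gives
$$
|\tilde\zeta_k|\le C(\sigma/\vartheta)^{k_*}\vartheta^k\le\vartheta^k
$$
for large $k_*$. The convergence is uniform on $\mathcal B$.

We have thus defined a continuous map of $\mathcal B$ into itself. By the Schauder–Tychonoff theorem it has a fixed point. At that point (A.5) holds, and $z_{k+1}=F_k(z_k,s_k,s_{k+1})$ by (A.4) and (A.8).

The paths $P_k(t;z_k,s_k,\lambda_k)$, $\bar t_k\le t\le\bar t_{k+1}$, therefore join into a single path $q$. By (A.2), for each $k>k_*$ it lies on $G_k=0$ at time $t_k+s_k$, where it undergoes a collision (2.3) with $\lambda_k>0$. We restrict $q$ to $t\ge\bar t_{k_*+1}$.

### A.3. Step three

We show that all gaps are otherwise positive. On $[\bar t_k,\bar t_{k+1}]$, the position and velocity of $q$ are within $C\rho^k$ of those of $q^\circ$.

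Consider first $\psi(s)=G_k(q(t_k+s))$ near $s=0$. Along a geodesic, the second derivative of $G_k$ is a smooth function of the state. Hence, on both sides of $s_k$,
$$
\psi''\ge h_k''-C\rho^k\ge-C\rho^k.
$$
Moreover, $\psi(s_k)=0$, and (2.3) gives $\psi'(s_k^\pm)=\pm\frac12\lambda_k|\nabla G_k|^2$. For some fixed $\varepsilon>0$ it follows that
$$
\psi(s)\ge\rho^k\big(\varepsilon|s-s_k|-C|s-s_k|^2\big).
$$
So there is $\delta>0$, independent of $k_*$, such that $\psi(s)>0$ for $|s|\le\delta$ and $s\ne s_k$, once $k_*$ is large.

For the remaining times we compare $q$ with $Y$. Moving the impulse from $t_k+s_k$ to $t_k$ changes positions by $O(\lambda_k|s_k|)=O(\sigma^k)$. The path $P_k(t;z,0,\lambda)$ is smooth in $(z,\lambda)$. By (A.7), therefore, in local coordinates,
$$
q(t)=q^\circ(t)+Y(t)+O(\vartheta^k),\qquad\bar t_k\le t\le\bar t_{k+1}.\tag{A.9}
$$

Fix a gap $g$, and consider the times at distance at least $\delta$ from all active contacts of $g$. They form a closed periodic set, on which every zero of $g(q^\circ(t))$ is a passive contact. By (iii) and compactness, there is $\varepsilon'>0$ such that each of these times, if it lies in $[\bar t_k,\bar t_{k+1}]$, satisfies one of the following:

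- $g(q^\circ(t))\ge\varepsilon'$;
- $q^\circ(t)$ lies in a fixed compact set near which $g$ is analytic, and $dg(Y(t))\ge\varepsilon'\rho^k$.

In the first case $g(q(t))>0$ for large $k$, by continuity. In the second, (A.9) gives
$$
g(q(t))\ge g(q^\circ(t))+\varepsilon'\rho^k-C\vartheta^k>0
$$
for large $k$. Thus $q$ is a regular motion. Its stated asymptotics follow from (A.6), (A.7) and (A.9). ∎

## Appendix B. Case I: Choice of the rotation

Call $R(t)^{\top}u$ an *antipodal curve* if $R$ is a free rotation of $K_2$ and (3.1) holds. Such a curve passes through $-v$ whenever it passes through $v$. We must show that some antipodal curve meets both $\Theta$ and its complement. Suppose instead that every antipodal curve that meets $\Theta$ lies in $\Theta$.

Use principal axes, so that $S_2$ is diagonal. The equation of motion shows that a block-diagonal $R(t)$ is free if each block is free. A $2\times2$ block rotating at constant speed is free.

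### B.1. Even dimension

Split the coordinates into pairs, and rotate each of the corresponding planes with angular velocity $\pi$ or $-\pi$, starting from $R(0)=I$. Then (3.1) holds with $W=-I$ for every $u$. By assumption, $\Theta$ is invariant under all the matrices $R(t)^{\top}$ so obtained.

Take two such rotations with the same pairing, which agree in one plane and are opposite in all the others. Their product rotates that plane alone. Rotations of coordinate planes generate $SO(d)$, so $\Theta$ is empty or the whole sphere. This is a contradiction.

### B.2. Odd dimension

Keep the last axis fixed and apply B.1 to the other coordinates, with $u_d=0$. It shows that the equator $\{v_d=0\}$ lies either in $\Theta$ or in its complement. Every antipodal curve crosses the equator. We therefore reach the same contradiction once we know that every point of the sphere lies on an antipodal curve.

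Split the coordinates into one triple and some pairs, and rotate the pairs as in B.1. It then suffices to prove the following statement in three dimensions: *for every $v\in\mathbb R^3$ there is a free rotation with $R(0)=I$ and $R(t+1)=WR(t)$, where $W$ is a half-turn about an axis orthogonal to $v$.*

If $v$ is orthogonal to a principal axis, steady rotation about that axis will do. This is always the case when two principal moments coincide. Assume therefore that $I_1<I_2<I_3$ and $v_2\ne0$.

Start from $R(0)=I$ with a unit angular momentum $M$ orthogonal to $v$. The vector $L(t)=R(t)^{\top}M$ moves on a level curve of $E=L\cdot\mathcal I^{-1}L$ on the unit sphere. The separatrix $E=1/I_2$ consists of two great circles through $\pm e_2$. The great circle orthogonal to $v$ is neither of them, and so meets them in finitely many points.

Let $M$ approach one of these points along that circle. Then $L(t)$ is periodic, with a period $T_M$ that depends continuously on $M$ and tends to infinity. By left invariance,
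$$
R(t+T_M)=R(T_M)R(t),
$$
and $R(T_M)$ is a rotation about $M$. Montgomery's formula [15] states that its angle is $E\,T_M-\Omega_M$ modulo $2\pi$, where $\Omega_M$ is the signed solid angle enclosed by the orbit of $L$.

The quantity $\Omega_M$ is continuous and bounded, while $E\to1/I_2$. Hence $E\,T_M-\Omega_M$ tends continuously to infinity, and it is an odd multiple of $\pi$ for some $M$. Rescaling time so that $T_M=1$ proves the statement. ∎

## Appendix C. Case II: The necessary condition

We prove Theorem 2(b). Work in the frame of the total centre of mass. Let $t_k\to\infty$, $k\ge1$, now denote the actual collision times, with multipliers $\lambda_k$ in (2.3) and gradients $n_k=\nabla g(q(t_k))$.

The function $f=|x|^2/2$ has $f''\ge0$ between collisions. At $t_k$, its derivative jumps by
$$
\lambda_k\Big(\frac1{m_1}+\frac1{m_2}\Big)u\cdot x\ge\varepsilon\lambda_k,
$$
for a fixed $\varepsilon>0$, by (4.1). Thus $f$ is convex. It is bounded along the sequence $t_k$, so it is nonincreasing, and $f'\to0$. Integrating twice gives
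$$
\varepsilon\sum_{k>1}\lambda_k(t_k-t_1)\le f(t_1)-f(\infty)<\infty.
$$
Lift the angles to the real line, and define
$$
Z(t)=\sum_{t_j>t}\lambda_j(t_j-t)\,n_j,\qquad q^\infty=q-Z.
$$
Then $Z(t)\to0$. The path $q^\infty$ has no velocity jumps, so it is a free motion. Its centres are bounded, hence at rest, and its angles follow a linear flow on the two-torus. Such a flow is recurrent, and $\liminf_{t\to\infty} g(q^\infty(t))\ge0$. It follows that $g(q^\infty(t))\ge0$ for all $t$.

The accumulation points of $q(t_k)$ are contact configurations in the closure of the orbit $q^\infty$. Suppose that the gradients at any two of them have positive scalar product. By compactness, $\langle n_j,n_k\rangle$ is then bounded below by a positive constant for all large $j,k$. Hence, for some $\varepsilon'>0$ and all large $k$,
$$
\langle n_k,Z(t_k)\rangle\ge\varepsilon'|Z(t_k)|>0.
$$
But then
$$
g(q^\infty(t_k))=-\langle n_k,Z(t_k)\rangle+O(|Z(t_k)|^2)<0
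$$
for large $k$, which is impossible. So the closure of $q^\infty$ contains two contact configurations with $\langle n,\tilde n\rangle\le0$.

In particular, $q^\infty$ is not constant. Nor is it dense in the torus: in that case the absence of overlap would force $|x|\ge a_1+a_2$, and all contacts would be tip to tip, with the same gradient. Therefore $q^\infty$ is periodic, and it is the required meshing. ∎

## Appendix D. Typical motions

### D.1. Bounded clusters

Given a regular motion with infinitely many collisions, join two bodies if they collide infinitely often. Let $\mathcal C$ be a connected component with at least two bodies. After some time its members collide only among themselves.

Let $X$ be the vector of their centres relative to their common centre of mass, with norm $|X|^2=\sum m_i|x_i|^2$, and put $r=|X|>0$. Between collisions,
$$
r''=|\dot X_\perp|^2/r,
$$
where $\dot X_\perp$ is the part of $\dot X$ orthogonal to $X$. At a collision, $\langle X,\dot X\rangle$ increases by $\lambda\,u\cdot(x_j-x_i)>0$. So $r$ is convex. By conservation of energy, $r'$ has a finite limit $v\geq0$.

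Suppose that $v>0$. Then $r\sim vt$ and $\int^\infty|\dot X_\perp|^2\,dt/t<\infty$. We can thus find collision-free times $T_n\to\infty$ at which $\dot X_\perp\to0$. Along a subsequence,
$$
X(T_n)/T_n\to\xi,\qquad\dot X(T_n)\to\xi,\qquad|\xi|=v.
$$
Since $\sum m_i\xi_i=0$, the $\xi_i$ are not all equal. Group the bodies according to the value of $\xi_i$. Let $\Pi$ be the orthogonal projection that replaces each centre by the centre of mass of its group, so that $\Pi\xi=\xi$.

As $\mathcal C$ is connected, there is a first collision after $T_n$ between different groups, at a time $T_n^*$. Up to that time $\Pi X$ is affine. For some $\varepsilon_n\to0$ we therefore have, at $T_n^*$,
$$
|\Pi X-T_n^*\xi|\le\varepsilon_nT_n^*,\qquad|X|\le(v+\varepsilon_n)T_n^*.
$$
Pythagoras' theorem gives $|X-\Pi X|^2\le4v\varepsilon_n(T_n^*)^2$, so $X(T_n^*)/T_n^*\to\xi$. Bodies in different groups are then at distances of order $T_n^*$, and cannot collide at that time.

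Hence $v=0$. The convex function $r$ is nonincreasing, and the cluster is bounded.

### D.2. Measure zero

We use the standard properties of a billiard with smooth walls [8, Chap. 6]. Along orbits with finitely many transversal collisions, the time-$t$ map is injective and is locally a diffeomorphism preserving Liouville measure. The states that collide exactly at a prescribed time form a null set.

Consider the subsystem $\mathcal C$ alone, with the position and velocity of its centre of mass removed. For $n\in\mathbb N$, let $\mathcal E_n$ be the set of states of energy at most $n$ that generate a regular motion with $|X(t)|\le n$ for all $t\ge0$ and with no collision at an integer time. This set has finite measure. The time-one map $\Psi$ sends it into itself, so $\mathcal E_n\setminus\Psi(\mathcal E_n)$ is null.

The function $V=\langle X,\dot X\rangle$ is bounded on $\mathcal E_n$, and therefore
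$$
\int_{\mathcal E_n}(V\circ\Psi-V)=0.
$$
On the other hand, by the computation in D.1,
$$
V\circ\Psi-V\ge\int_0^1|\dot X|^2\,dt.
$$
The right side is positive outside the null set $\{\dot X(0)=0\}$. So $\mathcal E_n$ is null.

Apart from the null set of motions that have a collision at a rational time, D.1 shows that every regular motion with infinitely many collisions has a subsystem $\mathcal C$ whose state lies in some $\mathcal E_n$ at some integer time. There are countably many choices of $\mathcal C$, of $n$ and of this time. Each gives a null set of initial states, which proves Theorem 4. ∎
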